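\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\title{{\bf Homological stability for quantum\\ representations of braid groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}

\newcommand\bproof{\noindent{\it Proof. }}
\newcommand\eproof{\hspace*{\fill}$\Box$\par\vspace{3mm}}
\def\bbC{\mathbb{C}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cZ{\mathcal{Z}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\one{\mathbf{1}}
\def\la{\lambda}
\def\Hom{\mathrm{Hom}}
\def\Aut{\mathrm{Aut}}
\def\inv{\mathrm{inv}}
\def\tr{\mathrm{tr}}
\def\br{\mathbin{\underline{\otimes}}}

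\begin{document}
\maketitle

\begin{abstract}
We study the homology of the braid groups with coefficients in the tensor
powers of an object $X$ of a unitary braided fusion category. In each degree
the Betti numbers are eventually quasi-polynomial in the number of strands,
and their growth is governed by the largest multiplicity of $X$ in a
connected \'etale algebra. They are bounded exactly when this multiplicity
is at most one. In that case we prove stability in a linear range and
express the stable homology in terms of local modules. This extends the
theorems of Ellenberg--Venkatesh--Westerland and Landesman--Levy on
non-splitting Hurwitz spaces to all such categories. In particular, for the
$SU(2)$ level $k$ representations with a non-trivial colour, stable homology
occurs only in the $D_{\rm even}$, $E_6$ and $E_8$ cases.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

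A basic problem in the topology of configuration spaces is to determine the
homology $H_i(B_n,V_n)$, for $n$ large compared with $i$, of the braid groups
with coefficients in a natural sequence of representations $V_n$. For
trivial coefficients the answer is due to Arnold \cite{Ar}, and stability
holds more generally for polynomial coefficient systems \cite{RWW}. The
representations that occur in rational conformal field theory are not of
this kind, as their dimensions usually grow exponentially. They are attached
to an object $X$ and a simple object $Y$ of a unitary braided fusion category
$\cC$, with $B_n$ acting through the braiding on
$$V_n=\Hom(Y,X^{\otimes n}).$$
Among them are the coloured Jones representations at roots of unity, and
the monodromy representations on the genus zero conformal blocks of the
Wess--Zumino--Witten models.

One family has been studied intensively, because of its applications to
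arithmetic statistics. If $\cC$ is the quantum double of a finite group $G$
and $X$ is spanned by a conjugacy class, we obtain the homology of the Hurwitz
spaces of branched $G$-covers of the disc. Ellenberg, Venkatesh and Westerland
\cite{EVW} proved stability in a linear range when the class is {\it
non-splitting}, that is, when it meets each subgroup in at most one conjugacy
class. Without this condition the Betti numbers are eventually
quasi-polynomial, by Davis and Schlank \cite{DS} and Bianchi and Miller
\cite{BM}. The stable homology was found by Landesman and Levy, first in the
non-splitting case \cite{LL1} and then for connected covers in general
\cite{LL2}. For an arbitrary braided vector space, Ellenberg, Tran and
Westerland \cite{ETW} expressed the homology through a quantum shuffle
algebra (see also \cite{KS}). Ellenberg and Shusterman \cite{ES} showed that it
vanishes in a linear range if the coinvariants vanish for large $n$.
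The stability theorems just quoted use that $B_n$ permutes a basis of tuples,
and they organise these tuples by the subgroup which they generate. For a
general category there is no such basis and $B_n$ usually has infinite image.
To our knowledge no stability theorem was available in this generality.

Here we prove one. The role of the subgroups is taken by the connected
\'etale algebras $E$ of $\cC$, which in conformal field theory are the local
extensions of the chiral algebra. We put
\begin{equation}\label{kappa}
\kappa(X)=\max_E\,\dim\Hom(X,E).
\end{equation}
For every $\cC$, $X$, $Y$ and $i$, the dimension of $H_i(B_n,V_n)$ is eventually
a quasi-polynomial in $n$ of degree at most $\kappa(X)-1$, and this degree is
attained for $i=0$, $Y=\one$ (Theorem \ref{fg}). So the condition
$\kappa(X)\leq1$ takes the place of non-splitting, and it is necessary for
stability. We prove that it is also sufficient. There is then a constant $a$
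such that
\begin{equation}\label{main}
H_i(B_n,X^{\otimes n})\simeq\bigoplus_E
H_i\big(B_n,X_E^{\otimes_E n}\big)^{\Aut(E)}\qquad\hbox{for } n\geq a(i+2),
\end{equation}
and both sides are periodic in $n$ in this range (Proposition \ref{range} and
Theorem \ref{stable}). Here $E$ runs over the connected \'etale algebras
generated by a non-zero morphism from $X$, and $X_E$ is the largest local
quotient of the free $E$-module on $X$. The same holds, with the same $a$,
in the presence of any number of further strands of another colour. If
$X_E=E$ for all these algebras, the stable homology lives in degrees $0$ and
$1$ and can be read off from the algebras themselves (Corollary
\ref{explicit}). For arbitrary $\kappa(X)$ we prove a local form of
Eq.~(\ref{main}) at each point of the spectrum of the ring of coinvariants
(Theorem \ref{local}). We do not obtain a linear range when $\kappa(X)\geq2$;
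for connected Hurwitz spaces such a range is known \cite{LL2}.

The homological framework is that of \cite{EVW,RW,ETW}, and the idea of finding
stable homology by comparing two-sided bar complexes is from \cite{LL1}.
Two further steps replace the combinatorics of tuples. The first is an operator
inequality, which gives Noether's degree bound for invariants in any
unitary braided fusion category. The second identifies the two-sided bar
complex of $E$ with a tensor algebra over the braided product of two copies of
$E$. This product is semisimple, and splitting it by its central
idempotents, a technique used by Evans and Pinto \cite{EP} for products of
Q-systems, gives the homology of the complex.

Section \ref{pre} fixes notation and recalls the complex that computes braid
homology. Section \ref{coinv} relates the coinvariants to \'etale algebras
and proves finite generation. The local comparison theorem is in Section
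\ref{product}, and the linear range is in Section \ref{stab}. In Section
\ref{su2} we work out the $SU(2)$ models.

\section{Preliminaries}\label{pre}

In this section $\cB$ is any braided fusion category over $\bbC$, taken to be
strict, with braiding $c$.

\subsection{Algebras in braided categories}

We allow infinite direct sums of objects. Such an object $M$ is determined by
its multiplicity spaces $\Hom(Y,M)$, $Y$ simple, which depend exactly on $M$.
We write $M^\inv=\Hom(\one,M)$. If a commutative $\bbC$-algebra acts on
$M$ by endomorphisms, then finite generation, support and extension of
scalars refer to the multiplicity spaces.

An algebra $F$ with multiplication $\mu$ is commutative if $\mu c=\mu$. Its
one-sided ideals are then two-sided, and $F^\inv$ is an ordinary commutative
algebra acting centrally on $F$. An algebra of finite length is {\it connected}
if $F^\inv=\bbC$, and {\it \'etale} if it is commutative and separable. We use
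the following facts.

\begin{enumerate}
\item[(A1)] The bimodules over a separable algebra $F$ form a semisimple
category, and $\otimes_F$ is exact. A connected \'etale algebra is simple.
Conversely, a simple algebra of finite length has a semisimple module
category by Coulembier, Stroi\'nski and Zorman \cite{CSZ}, and is
therefore separable \cite[Proposition 2.7]{DMNO}.

\item[(A2)] There are finitely many connected \'etale algebras up to
isomorphism \cite[Section 3]{DMNO}.

\item[(A3)] A module $M$ over a connected \'etale algebra $E$ is {\it local} if
the action is unchanged by $c_{M,E}c_{E,M}$. The local modules form a braided
fusion category $\cB_E^0$ under $\otimes_E$, and the maps
$M\otimes N\to M\otimes_EN$ commute with the braidings \cite{KO,DMNO}.

\item[(A4)] The {\it braided product} $F_1\br F_2$ of two algebras is
$F_1\otimes F_2$ with multiplication
$(\mu_1\otimes\mu_2)(1\otimes c_{F_2,F_1}\otimes1)$. It is separable if
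$F_1$ and $F_2$ are \cite[Section 3]{FRS}, and is then a product of simple
algebras; for Q-systems see \cite[Section 3]{EP}.
\end{enumerate}

For an object $X$ of finite length, $X_E$ denotes the largest local quotient of
the free module $E\otimes X$. Thus $\Hom_E(X_E,M)=\Hom(X,M)$ for local $M$, and
\begin{equation}\label{XE}
X_E\simeq\bigoplus_\tau\dim\Hom(X,\tau)\cdot\tau,
\end{equation}
where $\tau$ runs over the simple local modules.

\subsection{A complex for the braid groups}

Let $H_i(B_n,X^{\otimes n})$ be the object with multiplicity spaces
$H_i(B_n,\Hom(Y,X^{\otimes n}))$, and put
$$\cH_i=\cH_i(X)=\bigoplus_{n\geq0}H_i(B_n,X^{\otimes n}),\qquad
R=\cH_0,\qquad S=R^\inv .$$
We call $n$ the {\it weight}. The inclusions $B_n\times B_m\subset B_{n+m}$
make $\bigoplus_i\cH_i$ an algebra. It is commutative in the graded sense,
because the block braiding conjugates $B_n\times B_m$ to $B_m\times B_n$. In
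particular $S$ acts centrally. The algebra $R$ is the free commutative
algebra on $X$: homomorphisms from $R$ to a commutative algebra $F$ correspond
to morphisms $X\to F$. We write $R_+$ and $S_+$ for the parts of positive weight.

Give $X$ homological degree $1$, use the Koszul sign rule, and let
$T=\bigoplus_qX^{\otimes q}$ be the tensor algebra. Let
$\Delta:T\to T\br T$ be the homomorphism for which $X$ is primitive. Its
components are the signed sums of the positive braids lifting the
unshuffles. Let $A$ be the cobar construction of the coalgebra $T$. This is the
tensor algebra on $\bigoplus_{q\geq1}X^{\otimes q}$, with $X^{\otimes q}$ now in
degree $q-1$, and with the differential induced by $\Delta$. In weight $n$ it has
one copy of $X^{\otimes n}$ for each composition of $n$. It is the complex
obtained by tensoring $X^{\otimes n}$ with the Fox--Neuwirth--Salvetti free
resolution of the trivial $B_n$-module \cite{Sa,DCS}; see \cite{ETW,KS} for this
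form of it. Hence $H_i(A)=\cH_i$, compatibly with products.

All differential graded (dg) modules will lie in non-negative degrees. We write
$\tau_{\geq p}M\subset M$ for the good truncation and $\tau_{<p}M$ for the
quotient. The latter has a finite filtration whose factors are
quasi-isomorphic to the shifted $R$-modules $H_j(M)$, $j<p$.

Fix a commutative algebra $E$ and a morphism $f:X\to E$, so that we have
homomorphisms $A\to R\to E$. For a right dg $A$-module $M$, let
$$K(M)=M\otimes T\otimes E$$
be the two-sided twisted tensor product \cite[Chapter 2]{LV}. If $M$ is an
$R$-module $N$ in degree $0$, the differential on
$N\otimes X^{\otimes q}\otimes E$ is
\begin{equation}\label{diff}
d=\sum_{j=1}^q(-1)^{j-1}(l_j-r_j).
\end{equation}
Here $l_j$ moves the $j$th factor to the left by $c_{X^{\otimes(j-1)},X}$
and lets it act on $N$, while $r_j$ moves it to the right by
$c_{X,X^{\otimes(q-j)}}$ and multiplies it into $E$ through $f$. We need three
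standard properties.

\begin{enumerate}
\item[(K1)] The functor $K$ is exact and preserves quasi-isomorphisms, and the
inclusion $E\to K(A)$ is a quasi-isomorphism. For the last claim, filter by the
weight of $A\otimes T$ and use that the twisted product $A\otimes T$ has homology
$\one$.

\item[(K2)] If $H_j(M)=0$ for $j<p$, then $H_jK(M)=0$ for $j<p$,
$$H_pK(M)=H_0K(H_pM)=H_p(M)\otimes_RE,$$
and the natural map $H_{p+1}K(M)\to H_1K(H_pM)$ is onto. This follows by
filtering $K(M)$ by $q$.

\item[(K3)] If $M$ is a dg bimodule, then $K(M)$ is a left dg module. So $S$ acts
on $H_*K(M)$, compatibly with long exact sequences.
\end{enumerate}

\begin{lemma}\label{dga}
Let $F$ be a commutative algebra, regarded as an $R$-module through a morphism
$g:X\to F$. Then $K(F)$ is a dg algebra for the braided product
$F\br T\br E$. Its differential is the derivation which vanishes on $F$ and
$E$ and equals $g-f$ on $X$. For a right $F$-module $N$, we have
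$K(N)=N\otimes_FK(F)$, and this is a right dg $K(F)$-module.
\end{lemma}
\bproof
The braided product is generated by $F$, $X$ and $E$. The relations are the
multiplications of $F$ and $E$, together with three rules which reorder the
products $X\cdot F$, $E\cdot X$ and $E\cdot F$ by means of $c$. The derivation is
well defined provided that the first two rules remain true when $X$ is replaced
by its image under $g$ or under $f$. With $g$, the first rule is the
commutativity of $F$ and the second follows from the third. With $f$, the first
follows from the third and the second is the commutativity of $E$. Applying the
Leibniz rule to $X^{\otimes q}$ and reordering gives Eq.~(\ref{diff}). The last
assertion follows from the same formula.
\eproof

\section{Coinvariants and \'etale algebras}\label{coinv}

From now on $\cC$ is a unitary braided fusion category. Let $D=\sum_Yd_Y^2$ be its
global dimension and $\delta=\lfloor D\rfloor$. For an object $X$ and
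$0\leq i<j\leq n$, let $P_{ij}$ be the projection on $X^{\otimes n}$ which selects
the isotypic component of $\one$ in the product of the factors $i+1,\dots,j$.

\begin{lemma}\label{pigeon}
We have
$$2\sum_{i<j}P_{ij}\ \geq\ \frac{(n+1)(n+1-D)}{D}\cdot1 .$$
In particular the images of the $P_{ij}$ span $X^{\otimes n}$ if $n\geq\delta$.
\end{lemma}
\bproof
The braiding embeds $\cC$ in its Drinfeld centre $\cZ$, a unitary modular
category of global dimension $D^2$ \cite{Mu}. Let $\mathsf S$ be the unitary
modular matrix of $\cZ$, so that $\mathsf S_{\one,b}=d_b/D$. For a simple object
$b$ of $\cZ$, let $\ell_b$ be the multiplicity of $\one$ in the underlying object
of $\cC$. These are the multiplicities in the canonical Lagrangian algebra of
$\cZ$. They satisfy $\ell_b=\ell_{\bar b}$, $\sum_b\ell_bd_b=D$ and
$\mathsf S\ell=\ell$ \cite[Theorem 3.4]{KR}. Hence for a simple object $Y$ of
$\cC\subset\cZ$,
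\begin{equation}\label{loop}
\sum_b\ell_b\,\frac{\mathsf S_{b,Y}}{\mathsf S_{\one,Y}}
=\frac{D\,\ell_Y}{d_Y}=D\,\delta_{Y,\one}.
\end{equation}

Fix $b$. For $0\leq j\leq n$ define a unitary
$$u_j=(1\otimes c_{X^{\otimes(n-j)},b}^{-1})(c_{b,X^{\otimes j}}\otimes1):\quad
b\otimes X^{\otimes n}\to X^{\otimes n}\otimes b,$$
so that $b$ crosses the first $j$ strands on one side and the remaining strands
on the other. For $i<j$, the partial trace $\tr_b(u_i^*u_j)$ is a loop coloured by
$b$ around the strands $i+1,\dots,j$. On the component of these strands of
type $Y$ it is the scalar $\mathsf S_{b,Y}/\mathsf S_{\one,Y}$, up to replacing $b$
by $\bar b$. By Eq.~(\ref{loop}), $\sum_b\ell_b\tr_b(u_i^*u_j)=DP_{ij}$. Taking
adjoints gives the same value for $u_j^*u_i$, and for $i=j$ the sum is $D$.
With $u=\sum_ju_j$ we obtain
$$D\Big(n+1+2\sum_{i<j}P_{ij}\Big)=\sum_b\ell_b\,\tr_b(u^*u)\geq(n+1)^2,$$
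because every term is positive and the term $b=\one$ equals $(n+1)^2$. If
$n\geq\delta$ then $n+1>D$, and so $\sum_{i<j}P_{ij}$ is invertible.
\eproof

This is the only place where unitarity is used. The results of Sections
\ref{coinv}--\ref{stab} other than this inequality therefore hold for Galois
conjugates of unitary categories as well. The next statement is an analogue of
the nilpotency theorems of \cite{BI,BL} and of Noether's degree bound.

\begin{corollary}\label{noether}
(i) If $J$ is a non-unital algebra in $\cC$ with $J^\inv=0$, then $J^\delta=0$.\\
(ii) The algebra $S$ is generated in weights at most $\delta$, and $R$ is a
finitely generated $S$-module.
\end{corollary}
\bproof
For (i), apply Lemma \ref{pigeon} to the finite length subobjects of $J$. The
multiplication vanishes on the image of each $P_{ij}$. For (ii), apply the lemma
to the first $\delta$ factors of $X^{\otimes n}$. Since $S$ is central, we get
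$R_n=\sum_{k=1}^\delta S_kR_{n-k}$ for $n\geq\delta$. Taking invariants gives
$S_n=\sum_{k=1}^\delta S_kS_{n-k}$.
\eproof

\begin{lemma}\label{point}
Let $F$ be a commutative algebra in $\cC$. Suppose that $F^\inv$ is a finitely
generated algebra and that $F$ is a finitely generated $F^\inv$-module. Each maximal
ideal $\fm$ of $F^\inv$ lies in a unique maximal ideal $J$ of $F$. The quotient
$F/J$ is connected \'etale, and $J^\delta\subset\fm F$.
\end{lemma}
\bproof
The algebra $F/\fm F$ has finite length, and its invariants are
$F^\inv/\fm=\bbC$. So an ideal of it is proper if and only if it has no
invariants. The sum of all proper ideals is therefore proper, and its $\delta$th
power vanishes by Corollary \ref{noether}. The quotient is simple, hence \'etale
by (A1).
\eproof

A nilpotent non-unital subalgebra of a connected \'etale algebra generates a
nilpotent ideal, and so is zero. By Lemma \ref{point}, every unital subalgebra
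of a connected \'etale algebra is thus \'etale. We call $f:X\to E$
{\it generating} if $R\to E$ is onto. For Hurwitz spaces the following
spectrum was studied by Seguin \cite{Se}.

\begin{proposition}\label{spec}
The maximal ideals of $S$ correspond bijectively to the isomorphism classes of
pairs $(E,f)$, where $E$ is connected \'etale and $f:X\to E$ is generating.
The Krull dimension of $S$ is $\kappa(X)$.
\end{proposition}
\bproof
A pair gives a character $S\to E^\inv=\bbC$, and Lemma \ref{point} with $F=R$
gives the inverse construction. For each connected \'etale $E$, evaluation
defines a graded homomorphism from $S$ to the polynomial functions on
$\Hom(X,E)$. If $f$ annihilates $S_+$, the image of $R_+$ in $E$ has no invariants.
It is then nilpotent, so $f=0$. By the graded Nakayama lemma the morphism
$\Hom(X,E)\to\mathrm{Spec}\,S$ is finite, and its image has dimension
$\dim\Hom(X,E)$. These images cover $\mathrm{Spec}\,S$, and there are finitely
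many of them by (A2).
\eproof

\subsection{Finite generation of the homology}

The next argument follows \cite[Sections 4--6]{EVW}. We state it for an
arbitrary category, since we shall also apply it to local modules.

\begin{lemma}\label{fglemma}
Let $X$ be an object of a braided fusion category. Suppose that $S$ is a finitely
generated algebra and that $R$ is a finitely generated $S$-module. Then every
$\cH_p$ is a finitely generated $S$-module.
\end{lemma}
\bproof
Form $K$ with $E=\one$ and $f=0$. Let $N$ be a finitely generated graded
$R$-module. Each $H_qK(N)$ is finitely generated over the noetherian ring $S$. The
elements of $S_+$ are boundaries in the dg algebra $K(R)$, since
$d(R\otimes X)=R_+$. By Lemma \ref{dga} they act as zero on $H_qK(N)$, which
therefore has finite length.

Let $p\geq1$ and assume that $\cH_j$ is finitely generated for $j<p$. By the long
exact sequences, $H_{p+1}K(\tau_{<p}A)$ has finite length. As $H_pK(A)=0$, it maps
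onto $H_pK(\tau_{\geq p}A)=\cH_p/\cH_pR_+$. So $\cH_p$ is finitely generated over
$R$, and hence over $S$.
\eproof

\begin{theorem}\label{fg}
Let $X$ be an object of a unitary braided fusion category. Every $\cH_i(X)$ is a
finitely generated $S$-module. For each simple $Y$, the function
$$n\mapsto\dim H_i(B_n,\Hom(Y,X^{\otimes n}))$$
agrees for large $n$ with a quasi-polynomial of degree at most $\kappa(X)-1$,
which is zero if $\kappa(X)=0$. This degree is attained for $i=0$ and $Y=\one$.
In particular these functions are all bounded if and only if $\kappa(X)\leq1$.
\end{theorem}
\bproof
Combine Corollary \ref{noether}, Lemma \ref{fglemma} and Proposition \ref{spec}
with the Hilbert--Serre theorem. For $i=0$ and $Y=\one$ the function is the
Hilbert function of $S$.
\eproof

\section{Braided products and local modules}\label{product}

Let $E$ be a connected \'etale algebra in $\cC$. We write $T_E$, $A_E$, $R_E$, $S_E$
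and $\cH_i(X_E)$ for the objects of Section \ref{pre} formed from $X_E$ in
$\cC_E^0$. We also regard them as objects of $\cC$; note that $S_E=R_E^\inv$ in
either category. By (A3) the maps $X^{\otimes n}\to X_E^{\otimes_En}$ are
$B_n$-equivariant, so they give a homomorphism of dg algebras
$$\phi:A\to A_E .$$
Since $X_E^{\otimes_En}$ is a quotient of $E\otimes X^{\otimes n}$, the algebra $R_E$ is
a quotient of $E\otimes R$ as an $S$-module. Thus $R_E$ and $S_E$ are finitely
generated $S$-modules. By Lemma \ref{fglemma}, so is each $\cH_i(X_E)$.

Now fix a generating morphism $f:X\to E$, with maximal ideal $\fm\subset S$. It
extends to a module map $X_E\to E$, and so to a homomorphism $R_E\to E$. This
defines a maximal ideal $\fn=\fn_f$ of $S_E$ lying over $\fm$. We write $K$ for the
functor formed in $\cC$ from $f$, and $K_E$ for the functor formed in $\cC^0_E$
from $X_E\to E$. For a right dg $A_E$-module $M$ there is a natural chain map
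$$\pi:K(M)=M\otimes T\otimes E\longrightarrow K_E(M)=M\otimes_ET_E .$$

\begin{lemma}\label{key}
Let $N$ be a local $E$-module on which $R_E$ acts through $R_E\to E$. Then
$\pi:K(N)\to K_E(N)$ is a quasi-isomorphism.
\end{lemma}
\bproof
The map for $N$ is obtained from the map for $E$ by applying the exact functor
$N\otimes_E-$. So we may take $N=E$. By Lemma \ref{dga},
$\Gamma=K(E)=E\br T\br E$ is a dg algebra. Put
$$\Lambda=\Gamma_0=E\br E,\qquad W=\Gamma_1 .$$
Multiplication $\Lambda\otimes X^{\otimes q}\to\Gamma_q$ is an isomorphism, as it only
reorders the factors. Hence $\Gamma_q=W^{\otimes_\Lambda q}$, and $\Gamma$ is the tensor
algebra of the $\Lambda$-bimodule $W$.

The multiplication $\Lambda\to E$ is a homomorphism because $E$ is commutative.
Let $I$ be its kernel. The image of the bimodule map $d:W\to\Lambda$ is an ideal
contained in $I$. The two homomorphisms $E\to\Lambda/d(W)$ coming from the two
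factors agree on the image of $f$, so they are equal, as $f$ is generating.
It follows that $d(W)=I$.

By (A4) the algebra $\Lambda$ is separable. So $I=z\Lambda$ for a central idempotent
$z\in\Lambda^\inv$, and with $p=1-z$ we have $p\Lambda=E$. By (A1) the map $d:W\to I$
has a bimodule section. Let $y\in W^\inv$ be the image of $z$ under this section.
Then $y$ commutes with $\Lambda$, and $y=zy$, $dy=z$. Left multiplication by $y$ is
therefore a left $\Lambda$-linear contracting homotopy of the complex $z\Gamma$.

Insert $1=p+z$ at each of the $q+1$ positions in $W^{\otimes_\Lambda q}$, and sort the
summands by the first position at which $z$ occurs. This gives
$$\Gamma=\bigoplus_{q\geq0}(pWp)^{\otimes_Eq}\ \oplus\ \big(P\otimes_\Lambda z\Gamma\big),
\qquad
P=z\Lambda\oplus\bigoplus_{k\geq0}(pWp)^{\otimes_Ek}\otimes_EpWz .$$
Since $d(pW)=pI=0$, the differential vanishes on the first summand and on $P$.
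On the second summand it is $\pm1\otimes d$, so that summand is contractible.

It remains to identify $pWp$. As a left module, $pW$ is the free module
$E\otimes X$. The two copies of $E$ in $\Lambda$ act on it from the right by means of
$c$ and of $c^{-1}$, respectively, and $pWp$ is the largest quotient on which these
actions agree. Thus $pWp=X_E$. The map $\pi:\Gamma\to T_E$ is an algebra homomorphism
with $\pi(z)=0$. It kills the second summand and identifies the first with
$T_E$, which proves the lemma.
\eproof

In the group case Lemma \ref{key} is a statement about rack homology; compare
\cite{EG,LL1,LL2}. Let $\hat S$ and $\hat S_E$ be the completions at $\fm$ and $\fn$.
Then $\hat S_E$ is a finitely generated $\hat S$-module.

\begin{lemma}\label{complete}
The object $H_jK(A_E)\otimes_{S_E}\hat S_E$ is zero for $j>0$, and for $j=0$ the map
$\pi$ identifies it with $E$.
\end{lemma}
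\bproof
For a finitely generated $R_E$-module $N$, let $Q(N)$ be the cone of
$\pi:K(N)\to K_E(N)$. It is a complex of finitely generated $S_E$-modules, and is
exact and $S_E$-linear as a functor of $N$. By Lemma \ref{point}, a power of the
kernel of $R_E\to E$ annihilates $N/\fn^kN$. So $N/\fn^kN$ has a finite filtration
by modules as in Lemma \ref{key}, and $Q(N)/\fn^kQ(N)=Q(N/\fn^kN)$ is acyclic.
These complexes form a surjective inverse system. Their limit
$Q(N)\otimes_{S_E}\hat S_E$ is therefore acyclic as well.

Apply this to $N=\cH_j(X_E)$. By (K3), the flatness of $\hat S_E$ and the five
lemma, $\pi$ becomes an isomorphism on homology after tensoring with $\hat S_E$
for each module $\tau_{<p}A_E$. By (K2) the same holds for $A_E$. Finally
$H_*K_E(A_E)=E$ by (K1), and $S_E$ acts on it through $S_E/\fn$.
\eproof

\begin{theorem}\label{local}
Let $E$ be a connected \'etale algebra in a unitary braided fusion category, and
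let $f:X\to E$ be generating. For every $i$, the map $\phi$ induces an isomorphism
$$\cH_i(X)\otimes_S\hat S\ \simeq\ \cH_i(X_E)\otimes_{S_E}\hat S_E .$$
\end{theorem}
\bproof
Write $L_i\to L_i'$ for this map. Both sides are $R$-modules which are finitely
generated over $\hat S$. We first note a form of Nakayama's lemma. If $N$ is such a
module and $N\otimes_RE=0$, then $N=NJ$, where $J$ is the kernel of $R\to E$. As
$J^\delta\subset\fm R$, this gives $N=\fm N$, and so $N=0$.

For a dg $A$-bimodule $M$ and a dg $A_E$-bimodule $M'$, put
$$h_*(M)=H_*K(M)\otimes_S\hat S,\qquad h'_*(M')=H_*K(M')\otimes_{S_E}\hat S_E .$$
By flatness these have long exact sequences, and $h_*(\cH_j)=H_*K(L_j)$,
$h'_*(\cH_j(X_E))=H_*K(L_j')$. By (K1) and Lemma \ref{complete}, the map
$h_*(A)\to h'_*(A_E)$ is an isomorphism.

Suppose that $L_j\to L_j'$ is an isomorphism for all $j<i$. Then so is
$h_*(\tau_{<i}A)\to h'_*(\tau_{<i}A_E)$, and hence by the five lemma so is
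$h_*(\tau_{\geq i}A)\to h'_*(\tau_{\geq i}A_E)$. By (K2),
$$H_0K(L_i)\to H_0K(L_i')\ \hbox{ is bijective},\qquad
H_1K(L_i)\to H_1K(L_i')\ \hbox{ is onto}.$$
Since $H_0K=-\otimes_RE$ is right exact, Nakayama's lemma shows that $L_i\to L_i'$ is
onto. If $N$ is its kernel, the exact sequence
$$H_1K(L_i)\to H_1K(L_i')\to H_0K(N)\to H_0K(L_i)\to H_0K(L_i')$$
gives $N\otimes_RE=0$. Thus $N=0$, and the theorem follows by induction on $i$.
\eproof

\begin{remark}{\rm
Suppose that $X_E$ is a sum of $r$ copies of $E$, as happens whenever $E$ is
Lagrangian. Then
$\cH_i(X_E)=E\otimes\bigoplus_nH_i(B_n,(\bbC^r)^{\otimes n})$, where $B_n$ permutes the
factors. So near the point $(E,f)$ the homology is that of configurations of
points of $r$ colours in the plane, with trivial coefficients. For Hurwitz
spaces, stable homology of this form was found in \cite{LL2}.}
\end{remark}

\section{Stability in a linear range}\label{stab}

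In this section we assume that $\kappa(X)\leq1$. By Proposition \ref{spec} there is
an element $U\in S$, homogeneous of some weight $e\geq1$, such that $S/US$ is finite
dimensional. If $\kappa(X)=0$ we take $U=0$ and $e=1$. Choose $\nu\geq1$ such that
\begin{equation}\label{nu}
R_n\subset U^2R\quad\hbox{for all } n\geq\nu,\qquad\hbox{and put}\quad a=\nu+1 .
\end{equation}

Let $Z$ be any further object. We mark with a tilde the objects of Section
\ref{pre} formed from $\tilde X=X\oplus Z$. They are bigraded by the numbers $n$ and
$m$ of factors $X$ and $Z$. By Shapiro's lemma, the part of $\cH_i(\tilde X)$ of
bidegree $(n,m)$ is $H_i(B_{n,m},X^{\otimes n}\otimes Z^{\otimes m})$, where
$B_{n,m}\subset B_{n+m}$ is the subgroup preserving the set of the first $n$ strands.
The following argument is a version of those in \cite{EVW,RW}.

\begin{proposition}\label{range}
For all $i$, $m$ and $n\geq a(i+2)$, multiplication by $U$ is an isomorphism
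$$H_i(B_{n,m},X^{\otimes n}\otimes Z^{\otimes m})\to
H_i(B_{n+e,m},X^{\otimes(n+e)}\otimes Z^{\otimes m}).$$
The same holds for $X_E$ and $Z_E$ in $\cC_E^0$, for every connected \'etale
algebra $E$.
\end{proposition}
\bproof
The object $\tilde R_{n,m}$ is a quotient of $R_n\otimes Z^{\otimes m}$, so it lies in
$U^2\tilde R$ for $n\geq\nu$. The same is true for $\tilde R_E$, which is a quotient of
$E\otimes\tilde R$. We use nothing else, so it is enough to treat the first claim.

Lift $U$ to an invariant of $\tilde A$ of degree $0$, and let $M$ be the cone of left
multiplication by this lift, with the source shifted by $e$ in $n$. It is a right dg
$\tilde A$-module. The homology $H_p(M)$ is an extension of the kernel of $U$ on
$\cH_{p-1}(\tilde X)$ by its cokernel on $\cH_p(\tilde X)$. As $U$ is central, $H_p(M)$ is
annihilated by $U^2$, and hence by $\tilde R_{n,m}$ for $n\geq\nu$.

Let $t_p$ be the supremum of the $n$ which occur in $H_p(M)$. We claim that
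\begin{equation}\label{tp}
t_p\leq ap+\nu-1+e .
\end{equation}
Form $K$ with the algebra $\one$ and the zero morphism. By (K1), the homology of $K(M)$
has $n\leq e$. By (K2) there is an exact sequence
$$H_{p+1}K(\tau_{<p}M)\to H_p(M)/H_p(M)\tilde R_+\to H_pK(M).$$
The first term is built from subquotients of
$H_j(M)\otimes\tilde X^{\otimes(p+1-j)}$ with $j<p$. By induction it has
$$n\leq\max_{j<p}\,(t_j+p+1-j)\leq\max_{j<p}\,(\nu j+\nu+p+e)=ap+e$$
(for $p=0$ it is zero). So $H_p(M)$ is generated by its part with $n\leq ap+e$, and
Eq.~(\ref{tp}) follows.

If $n\geq a(i+2)$, then $n+e$ exceeds both $t_i$ and $t_{i+1}$. The long exact
sequence of the cone gives the result.
\eproof

Let $\cE(X)$ be a set of representatives of the connected \'etale algebras which admit
a non-zero generating morphism from $X$. It is finite, and it is empty if
$\kappa(X)=0$. For $E\in\cE(X)$ the space $\Hom(X,E)$ is a line, on which $\Aut(E)$ acts
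through a faithful character $\chi$. An automorphism $\alpha$ of $E$ also acts on
$X_E^{\otimes_En}\otimes_EZ_E^{\otimes_Em}$, by the map induced by $\alpha\otimes1$ on
$E\otimes X^{\otimes n}\otimes Z^{\otimes m}$. This action commutes with the braid group and
fixes the image of $\phi$.

\begin{theorem}\label{stable}
Let $X$ be an object of a unitary braided fusion category with $\kappa(X)\leq1$, and let
$a$ be as in Eq.~(\ref{nu}). For $E\in\cE(X)$ the group $\Aut(E)$ is finite and
cyclic. For every object $Z$, all $i,m\geq0$ and all $n\geq a(i+2)$, the natural map
$$\Phi:H_i(B_{n,m},X^{\otimes n}\otimes Z^{\otimes m})\longrightarrow
\bigoplus_{E\in\cE(X)}
H_i\big(B_{n,m},X_E^{\otimes_En}\otimes_EZ_E^{\otimes_Em}\big)^{\Aut(E)}$$
is an isomorphism. In particular the left side vanishes in this range if
$\kappa(X)=0$.
\end{theorem}
\bproof
Let $E\in\cE(X)$, let $f:X\to E$ be non-zero, and let $\fm\subset\tilde S$ be the maximal
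ideal of the pair $(E,f\oplus0)$. We first find, for each $E'\in\cE(X)$, the maximal
ideals $\fn'$ of $\tilde S_{E'}$ lying over $\fm$.

By Lemma \ref{point}, such an ideal gives a connected \'etale quotient $F$ of
$\tilde R_{E'}$. It is generated by an embedding $\iota:E'\to F$ together with a morphism
$g:X\oplus Z\to F$. The subalgebra generated by $g$ is \'etale, and with $g$ it forms a
pair whose maximal ideal is $\fm$. By Proposition \ref{spec} this pair is isomorphic
to $(E,f\oplus0)$. So $g$ vanishes on $Z$ but not on $X$. Since $\dim\Hom(X,F)\leq1$, we
have $g|_X=\iota f'$ for some non-zero $f':X\to E'$. It follows that $\iota$ is an
isomorphism and that $(E',f')\simeq(E,f)$.

Thus there is no such ideal unless $E'=E$, and for $E'=E$ they are the ideals
$\fn_{\alpha f\oplus0}$ with $\alpha\in\Aut(E)$. These are distinct. Indeed, by Lemma
\ref{point} the ideal determines the kernel of $\tilde R_E\to E$, and this homomorphism is
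the identity on $E$. Only finitely many maximal ideals lie over $\fm$, so $\Aut(E)$ is
finite, and it is cyclic because $\chi$ is faithful. It permutes these ideals simply
transitively.

Now sum over $n$ and $m$, so that $\Phi$ is a map of finitely generated bigraded
$\tilde S$-modules. The $\fm$-adic completion of $\cH_i(\tilde X_{E'})$ is the direct sum of
its completions at the ideals over $\fm$. So the completion of the target of $\Phi$
projects isomorphically onto the completion of $\cH_i(\tilde X_E)$ at $\fn_{f\oplus0}$. By
Theorem \ref{local}, $\Phi$ is an isomorphism after completion at $\fm$.

Let $\Sigma$ be the support of $\ker\Phi\oplus\mathrm{coker}\,\Phi$. It is closed, and invariant
under the action of $\bbC^\times$ given by the grading $m$. Suppose that $U$ is non-zero
at some point of $\Sigma$. Letting the parameter in $\bbC^\times$ tend to $0$, we find a
point $(E,g)$ of $\Sigma$ at which $U$ is non-zero and all invariants with $m>0$ vanish.
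The ideal of $E$ generated by $g(Z)$ then has no invariants, so $g=f\oplus0$, and
$f\neq0$ since $U\neq0$ there. We have just shown that no such point lies in $\Sigma$.
Hence $U$ acts nilpotently on the kernel and cokernel of $\Phi$. By Proposition
\ref{range}, it maps their parts of bidegree $(n,m)$ isomorphically to those of bidegree
$(n+e,m)$ for $n\geq a(i+2)$. So these parts are zero.
\eproof

For $E\in\cE(X)$, let $E_{[n]}$ be the subobject of $E$ on which $\Aut(E)$ acts by
$\chi^n$. By Eq.~(\ref{XE}), we have $X_E\simeq E$ exactly when $\Hom(X,\tau)=0$ for every
simple local module $\tau\neq E$.

\begin{corollary}\label{explicit}
Suppose that $\kappa(X)\leq1$ and that $X_E\simeq E$ for all $E\in\cE(X)$. Then for
$n\geq a(i+2)$,
$$H_i(B_n,X^{\otimes n})\simeq
\begin{cases}\bigoplus_{E\in\cE(X)}E_{[n]}&\hbox{if } i=0,1,\\[1mm]
0&\hbox{if } i\geq2.\end{cases}$$
\end{corollary}
\bproof
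A non-zero $f:X\to E$ identifies $X_E^{\otimes_En}$ with $E$. Under this identification
$B_n$ acts trivially and $\alpha\in\Aut(E)$ acts as $\chi(\alpha)^{-n}\alpha$. For $n\geq2$
the space $H_i(B_n,\bbC)$ is $\bbC$ if $i=0,1$ and is zero otherwise \cite{Ar}. Now apply
Theorem \ref{stable} with $m=0$.
\eproof

\section{The $SU(2)$ level $k$ models}\label{su2}

Let $\cC$ be the $SU(2)$ level $k$ category, with simple objects $\la_0,\dots,\la_k$. The
spaces $\Hom(\la_l,\la_j^{\otimes n})$ carry the coloured Jones representations of
$B_n$. By \cite{KO} the non-trivial connected \'etale algebras are those of Table
\ref{ade}, each unique up to isomorphism. In the two exceptional cases the simple
local modules are the blocks of the corresponding modular invariant of \cite{CIZ}.

\begin{table}[htb]
\begin{center}
{\footnotesize
\begin{tabular}{|c|c|c|c|}\hline\hline
Diagram&Level&Algebra $E$&Other simple local modules\\ \hline\hline
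$D_{k/2+2}$&$4\mid k$&$\la_0\oplus\la_k$&none contains $\la_k$\\
$E_6$&$10$&$\la_0\oplus\la_6$&$\la_3\oplus\la_7,\quad\la_4\oplus\la_{10}$\\
$E_8$&$28$&$\la_0\oplus\la_{10}\oplus\la_{18}\oplus\la_{28}$&
$\la_6\oplus\la_{12}\oplus\la_{16}\oplus\la_{22}$\\ \hline
\end{tabular}}
\end{center}
\caption{The non-trivial connected \'etale algebras for $SU(2)$ at level $k$}\label{ade}
\end{table}

\begin{corollary}
Let $1\leq j\leq k$. There is a constant $a$, depending only on $k$, such that for
$n\geq a(i+2)$ the space $H_i(B_n,\Hom(\la_l,\la_j^{\otimes n}))$ is zero, with the following
exceptions. In each of them $i=0$ or $1$ and the space is one dimensional.
\begin{enumerate}
\item $4\mid k$ and $j=k$, with $l=0$ for even $n$ and $l=k$ for odd $n$.
\item $k=10$ and $j=6$, with $l=0$ or $6$.
\item $k=28$ and $j=10$ or $18$, with $l=0$, $10$, $18$ or $28$.
\end{enumerate}
If $(k,j)$ is not one of these pairs, then also
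$H_i(B_{n,m},\la_j^{\otimes n}\otimes Z^{\otimes m})=0$ in the same range, for every object
$Z$ and every $m$.
\end{corollary}
\bproof
The algebras in Table \ref{ade} are multiplicity free, so $\kappa(\la_j)\leq1$, and
$\kappa(\la_j)=0$ unless $(k,j)$ is listed. In the latter situation Theorem \ref{stable}
gives the vanishing statements.

A subalgebra of a connected \'etale algebra is again \'etale. So in each listed case
$\cE(\la_j)$ consists of the smallest algebra $E$ in the table which contains $\la_j$. The
last column shows that $(\la_j)_E\simeq E$. In the first case $\Aut(E)$ has order $2$, with
$E_{[0]}=\la_0$ and $E_{[1]}=\la_k$. In the other two cases $\Aut(E)$ is trivial. Otherwise
the fixed algebra, whose dimension is $d_E/|\Aut(E)|$, would be a proper \'etale
subalgebra, hence of dimension $1$ or $2$. This is impossible because $d_E$ is not an
integer. Corollary \ref{explicit} completes the proof.
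\eproof

\end{document}
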